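# Finite length of exceptional theta lifts: uniform bounds for all real forms, and the pair $D_4\times D_4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Loke and Savin proved that big theta lifts have finite length for thirteen split dual pairs in $E_6,E_7,E_8$. They left open the fourteenth pair, $D_4\times D_4\subset E_8$. We show that the length is bounded independently of the representation being lifted. This holds for all real forms and for the complex groups, for all higher theta lifts, and for every exceptional pair with matching Casimir operators other than $D_4\times D_4$. We also settle the question for every real form of $D_4\times D_4\subset E_8$. If the two members are not isomorphic, every big theta lift has finite length. If they are isomorphic, as in the split case, none does.

## 1. Introduction

### 1.1. Setting

Let $\mathfrak e$ be a complex simple Lie algebra of exceptional type, with invariant form $(\ ,\ )$ normalized so that long roots have square length $2$. Let $\mathcal O$ be its minimal nonzero nilpotent orbit. A *pair* consists of a nonzero semisimple subalgebra $\mathfrak g_1$ and its centralizer $\mathfrak g_2$. There is an orthogonal decomposition
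$$\mathfrak e=\mathfrak g\oplus V,\qquad \mathfrak g=\mathfrak g_1\oplus\mathfrak g_2 .$$
We write $x_i$ for the component of $x\in\mathfrak e$ in $\mathfrak g_i$.

Let $E$ be a real reductive group, not necessarily linear, whose Lie algebra $\mathfrak e_0$ is a real form of $\mathfrak e$. Let $G_1,G_2\subset E$ be commuting reductive subgroups with complexified Lie algebras $\mathfrak g_1,\mathfrak g_2$, stable under a Cartan involution $\theta$. Write $K,K_1,K_2$ for the maximal compact subgroups, and $\mathfrak e=\mathfrak k\oplus\mathfrak p$, $\mathfrak g_i=\mathfrak k_i\oplus\mathfrak p_i$ for the Cartan decompositions.

Call a finite-length $(\mathfrak e,K)$-module $\Omega$ *small* if the associated variety of its annihilator lies in $\overline{\mathcal O}$. Every minimal representation is small. For an irreducible $(\mathfrak g_2,K_2)$-module $\pi$, put
$$\Theta_j(\pi)=H_j(\mathfrak g_2,K_2;\Omega\otimes\pi^\vee).$$
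These are $(\mathfrak g_1,K_1)$-modules, and $\Theta(\pi)=\Theta_0(\pi)$ is the big theta lift. The smooth lift $\Theta^\infty(\pi)$ is the space of Hausdorff $G_2$-coinvariants of $\Omega^\infty\widehat\otimes(\pi^\vee)^\infty$, where the superscript $\infty$ denotes Casselman–Wallach globalization. Lifts from $G_1$ to $G_2$ are defined in the same way.

In Theorem A we also allow $E,G_1,G_2$ to be complex groups regarded as real groups. Then $\mathfrak e,\mathfrak g_i,\overline{\mathcal O}$ are replaced by products of two copies.

### 1.2. Previous results

For classical dual pairs, Howe [H] proved finite length. Kitagawa [Ki] proved a uniform bound that includes the higher lifts.

For exceptional pairs, the best general result is due to Loke and Savin [LS]. They take $E$ split of type $E_6,E_7,E_8$, with $\Omega$ its spherical minimal representation, and $\mathfrak g_1$ a split member of the chain
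$$A_1\subset A_2\subset G_2\subset D_4\subset F_4 .$$
They prove that $\Theta(\pi)$ has finite length, in both directions, for thirteen of the fourteen resulting pairs. For $D_4\times D_4\subset E_8$ they cite a $p$-adic result of Weissman and expect some quotients to have infinite multiplicity, but do not prove this.

Savin [S1, S2] has since determined the irreducible quotients for four of the thirteen split pairs. Various non-split pairs have been studied individually; see for example [Lo, GLPS, BLS].

### 1.3. New results

Call an invariant symmetric form on $\mathfrak g_i$ *positive* if it is negative definite on a compact real form. Call the pair **balanced** if there are positive invariant forms $q_1,q_2$ with
$$q_1(x_1,x_1)=q_2(x_2,x_2)\qquad\text{for all }x\in\mathcal O .$$
This is the classical limit of the statement that Casimir operators of the two members match on a minimal representation. It depends only on the complex pair.

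By *the pair $D_4\times D_4$* we mean the pair in $E_8$ for which $\mathfrak g_1$ is the subalgebra of type $D_4$ and Dynkin index one, that is, the regular $D_4$.

**Theorem A.** *Let $(\mathfrak g_1,\mathfrak g_2)$ be a balanced pair other than $D_4\times D_4$. Take any real form, or the complex groups, and any small $\Omega$. There is a constant $C$ such that, for every irreducible Harish-Chandra module $\pi$ of either member,*
$$\sum_{j\ge0}\operatorname{length}\Theta_j(\pi)\le C .$$
*Moreover, $\Theta^\infty(\pi)$ is a Casselman–Wallach representation of length at most $C$.*

In Section 2 we check that all fourteen pairs of [LS] are balanced. So are their analogues in $F_4$ and $G_2$, and the following nine further pairs, where $T_1$ is a one-dimensional torus:

- in $E_6$: $\ A_3\times A_1^2T_1,\quad B_3\times A_1T_1,\quad B_4\times T_1,\quad D_5\times T_1$;
- in $E_7$: $\ B_3\times B_2A_1,\quad B_4\times A_1^2,\quad D_5\times A_1T_1,\quad B_5\times A_1,\quad E_6\times T_1$.

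Thus Theorem A contains the main theorem of [LS], and strengthens its conclusion for the thirteen split pairs as well.

**Theorem B.** *Let $E$ be the linear group $E_{8(8)}$ or $E_{8(-24)}$, and let $\Omega$ be its minimal representation. Let $G_1,G_2$ be the connected subgroups given by a real form of the pair $D_4\times D_4$.*

*(a) If $G_1\not\cong G_2$, then $\Theta(\pi)$ has finite length for every irreducible $\pi$, in both directions.*

*(b) If $G_1\cong G_2$, then, for a suitable identification of the two groups, every irreducible $\pi$ satisfies*
$$\dim\operatorname{Hom}_{\mathfrak g,K_1\times K_2}(\Omega,\pi^\vee\boxtimes\pi)=\infty .$$
*In particular, neither $\Theta(\pi)$ nor $\Theta^\infty(\pi)$ ever has finite length.*

For the split pair, (b) proves the expectation of [LS], and does so for every $\pi$. In (a) there is no uniform bound in general: for $\mathrm{Spin}(4,4)\times\mathrm{Spin}(8)$ the lengths are known to be unbounded ([Lo]; see [We, Theorem 4.1]).

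The main new ingredient in Theorems A and B(a) is Proposition 3.2, a statement about the complex orbit $\mathcal O$. It replaces the branching computations and matrix-coefficient estimates of [LS]. For B(b) we restrict $\Omega$ to a subgroup of type $D_8$ and apply the doubling method of Piatetski-Shapiro and Rallis [GPR].

## 2. Quadrics on the minimal orbit

We first recall some standard facts. If $(e,h,f)$ is the $\mathfrak{sl}_2$-triple of a long root, then $\operatorname{ad}h$ defines a grading $\mathfrak e=\bigoplus_{k=-2}^2\mathfrak e(k)$ with
$$\mathfrak e(2)=\mathbb Ce,\qquad \mathfrak e(0)=\mathbb Ch\oplus\mathfrak m,\qquad \dim\mathfrak e(1)=2h^\vee(\mathfrak e)-4 .$$
Here $\mathfrak m$ is the centralizer of the triple, and $h^\vee$ denotes the dual Coxeter number. We have $[\mathfrak e,e]=\mathbb Ch\oplus\mathfrak e(1)\oplus\mathbb Ce$. For $x\in\mathcal O$ we have $[x,[x,y]]=-2(x,y)x$, and hence
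$$([x,y],[x,z])=2(x,y)(x,z)\qquad(x\in\mathcal O,\ y,z\in\mathfrak e).\tag{1}$$

Let $\mathfrak a\subset\mathfrak e$ be semisimple, with orthonormal basis $X_i$ and Casimir operator $C_{\mathfrak a}=\sum(\operatorname{ad}X_i)^2$. Write $x_{\mathfrak a}$ for the orthogonal projection of $x$ to $\mathfrak a$. Putting $y=z=X_i$ in (1) and summing shows that
$$Q_{\mathfrak a}(x):=(C_{\mathfrak a}x,x)+2(x_{\mathfrak a},x_{\mathfrak a})\quad\text{vanishes on }\mathcal O.\tag{2}$$

**Subalgebras of index one.** Suppose $\mathfrak g_1$ is simple of Dynkin index one. The coroot $h'$ of its highest root has square length $2$, so it is the coroot of a long root of $\mathfrak e$. Its eigenvalues on $V$ therefore lie in $\{0,\pm1\}$, and
$$\dim\{v\in V:[h',v]=v\}=2\big(h^\vee(\mathfrak e)-h^\vee(\mathfrak g_1)\big).\tag{3}$$
Since $V^{\mathfrak g_1}=0$, the module $V$ is a sum of irreducible modules of *level one*, meaning that their highest weights take the value $1$ on $h'$.

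For $\mathfrak g_1=A_1,A_2,G_2,D_4,F_4,E_6$, the level-one modules are permuted transitively by diagram automorphisms. So $C_{\mathfrak g_1}$ acts on $V$ by a scalar, namely $c=\frac32,\frac83,4,7,12,\frac{52}3$ respectively. Then
$$Q_{\mathfrak g_1}(x)-c(x,x)=\big(2h^\vee(\mathfrak g_1)+2-c\big)(x_1,x_1)-c\,(x_2,x_2)$$
vanishes on $\mathcal O$. Since $0<c<2h^\vee(\mathfrak g_1)+2$, these pairs are balanced. They include the fourteen pairs of [LS] and $E_6\times T_1\subset E_7$.

**Orthogonal subalgebras.** For $(\mathfrak e,n)=(F_4,9),(E_6,10),(E_7,12)$ we have $\mathfrak e=\mathfrak{so}_n\oplus\mathfrak z\oplus S$. Here $\mathfrak z=0,T_1,A_1$ respectively, and $S$ is a sum of spin or half-spin modules.

Let $n=a+b$ with $a>b\ge0$, and take $\mathfrak g_1=\mathfrak{so}_a$. Then $\mathfrak g_2=\mathfrak{so}_b\oplus\mathfrak z$. Put $R_k=Q_{\mathfrak{so}_k}/(k-1)$. On the five summands
$$\mathfrak{so}_a,\quad\mathfrak{so}_b,\quad\mathfrak z,\quad\mathbb C^a\otimes\mathbb C^b,\quad S,$$
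the forms $R_a$ and $R_n$ are multiples of $(x,x)$ with coefficients $(2,0,0,1,\frac a8)$ and $(2,2,0,2,\frac n8)$. Put $t=(a-b)/(16-n)>0$. The form
$$2R_a-R_n-t\big(2(x,x)-R_n\big)$$
vanishes on $\mathcal O$ and has coefficients $(2,-2,-2t,0,0)$. These pairs are therefore balanced. This accounts for the rest of the list in §1.3.

## 3. The geometric argument

Fix a balanced pair. Choose a compact real form of $\mathfrak e$ whose conjugation preserves $\mathfrak g_1$, and let $x\mapsto x^*$ be minus that conjugation. When a real form is given, we use the compact form determined by $\theta$. Then $\|x\|^2=(x,x^*)$ defines a Hermitian norm, and $\mathfrak g_1,\mathfrak g_2,V$ are $*$-stable. Also $q_i(x,x^*)>0$ for $0\ne x\in\mathfrak g_i$. Put
$$Q(x,y)=q_1(x_1,y_1)-q_2(x_2,y_2).$$

The compact group is transitive on the lines in $\mathcal O$. Hence, for $e\in\mathcal O$ with $\|e\|=1$, the elements $e$, $h=[e,e^*]$, $e^*$ form a long-root $\mathfrak{sl}_2$-triple. Let $\mathfrak s_e$ be their span.

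**Lemma 3.1.** *If $e_1=h_2=0$, or if $e_2=h_1=0$, then $\mathfrak s_e\subset V$.*

*Proof.* The form $Q$ vanishes on the nilpotent cone of $\mathfrak s_e$, so its restriction to $\mathfrak s_e$ is a multiple of $(\ ,\ )$. Thus $Q(h,h)=2Q(e,e^*)$. In the first case this reads
$$q_1(h_1,h_1)=-2q_2(e_2,e_2^*).$$
Since $h=h^*$, positivity gives $h_1=e_2=0$. The second case is symmetric. ∎

**Proposition 3.2.** *If $\mathfrak s_e\subset V$ for some $e$, then the pair is $D_4\times D_4$. Moreover, the centralizer of $\mathfrak s_e$ in $\mathfrak g$ is the graph of an isomorphism $\mathfrak g_1\to\mathfrak g_2$.*

*Proof.* Steps 1 and 2 are an infinitesimal version of the Marle–Guillemin–Sternberg normal form of a moment map.

**Step 1: the stabilizer.** Let $\mathfrak h=\mathfrak g\cap\mathfrak m$ be the centralizer of $\mathfrak s_e$ in $\mathfrak g$. It is $*$-stable, and so is its orthogonal complement $\mathfrak r$ in $\mathfrak g$. For $X\in\mathfrak g$,
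$$\|[X,e]\|^2-\|[X,e^*]\|^2=([X^*,X],h)=0 .$$
Hence $\mathfrak h$ is also the centralizer of $e$ in $\mathfrak g$.

Let $\mu:\mathfrak e\to\mathfrak g$ be the projection, and put $T=[\mathfrak e,e]$. An element of $\mathfrak g$ is orthogonal to $T$ exactly when it commutes with $e$. So $\mu(T)=\mathfrak r$.

For $Y\in\mathfrak e$, the form $Q$ vanishes along the curve $\exp(t\operatorname{ad}Y)e$. Since $\mu(e)=0$, the coefficients of $t^2$ and $t^3$ give
$$Q(\mu[Y,e],\mu[Y,e])=0,\qquad Q(\mu[Y,e],\mu[Y,[Y,e]])=0.\tag{4}$$

The first identity says that $\mathfrak r$ is totally isotropic for $Q$. As $\mathfrak r$ is $*$-stable, positivity gives $\mathfrak r\cap\mathfrak g_i=0$. Therefore $\mathfrak h$ projects onto each $\mathfrak g_i$. It follows that $\mathfrak a_i=\mathfrak h\cap\mathfrak g_i$ is an ideal of $\mathfrak g_i$; let $\mathfrak d_i$ be its orthogonal complement in $\mathfrak g_i$. By Goursat's lemma,
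$$\mathfrak h=\mathfrak a\oplus\mathfrak d,\qquad \mathfrak a=\mathfrak a_1\oplus\mathfrak a_2,$$
where $\mathfrak d$ is the graph of an isomorphism $\mathfrak d_1\to\mathfrak d_2$.

The algebra $\mathfrak d$ is semisimple because $\mathfrak g_1$ is. It is nonzero because $e\in V$ does not centralize $\mathfrak g_1$. The space $\mathfrak r\subset\mathfrak d_1\oplus\mathfrak d_2$ is the adjoint module of $\mathfrak d$, and $\mathfrak a$ acts trivially on it.

By invariance, $\mathfrak a$ is $Q$-orthogonal to the semisimple ideal $\mathfrak d_1\oplus\mathfrak d_2$. On that ideal $Q$ is nondegenerate, and $\mathfrak r$ is totally isotropic of half the dimension. So the $Q$-orthogonal complement of $\mathfrak r$ in $\mathfrak g$ is $\mathfrak a\oplus\mathfrak r$.

**Step 2: the module $\mathfrak e(1)$.** The space $T$ carries the $\mathfrak h$-invariant symplectic form
$$\omega([Y,e],[Y',e])=(Y,[Y',e]).$$
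The subspace $T_0=T\cap V$ is the $\omega$-orthogonal complement of $[\mathfrak g,e]$, and it contains $[\mathfrak g,e]$.

Let $u=[Y,e]\in T_0$. Replace $Y$ by $Y+tY'$ in the second identity of (4) and take the coefficient of $t$. This gives $Q(\mu[Y',e],\mu[Y,u])=0$ for all $Y'$. Hence $\mu[Y,u]\in\mathfrak a\oplus\mathfrak r$, which is orthogonal to $\mathfrak d$ for $(\ ,\ )$. Consequently
$$\omega([X,u],u)=(X,[Y,u])=0\qquad(X\in\mathfrak d,\ u\in T_0).$$
The form $\omega([X,u],u')$ is symmetric in $u,u'$, so it vanishes on $T_0$. Thus $[\mathfrak d,T_0]\subset[\mathfrak g,e]$.

In the $\mathfrak h$-stable filtration $[\mathfrak g,e]\subset T_0\subset T$, the first and last graded pieces are isomorphic to $\mathfrak r$. We have just shown that $\mathfrak d$ acts trivially on the middle one. Since $T=\mathbb Ch\oplus\mathfrak e(1)\oplus\mathbb Ce$, complete reducibility gives an isomorphism of $\mathfrak h$-modules
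$$\mathfrak e(1)\cong\mathfrak r\oplus\mathfrak r\oplus U,\qquad\text{with }\mathfrak d\text{ acting trivially on }U.\tag{5}$$

**Step 3: the possibilities for $\mathfrak d$.** By (5), $\dim\mathfrak d\le h^\vee(\mathfrak e)-2$. This excludes $\mathfrak e=G_2$.

In the other cases $\mathfrak m$ is simple of index one. Comparing the Killing forms of $\mathfrak e$ and $\mathfrak m$ gives
$$\operatorname{tr}_{\mathfrak e(1)}(\operatorname{ad}X)^2=I\cdot(X,X)\quad(X\in\mathfrak m),\qquad I=h^\vee(\mathfrak e)-h^\vee(\mathfrak m).$$
Let $\mathfrak d'$ be a simple ideal of $\mathfrak d$, and let $j$ be its Dynkin index in $\mathfrak e$. Then $j$ is the sum of the indices of its two projections, so $j\ge2$. By (5),
$$4h^\vee(\mathfrak d')=Ij .$$
Together with the bound on the dimension, this leaves the following cases, all with $j=2$.

| $\mathfrak e$ | $\mathfrak m$ | $I$ | bound on $\dim\mathfrak d$ | possible $\mathfrak d'$ |
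|---|---|---|---|---|
| $F_4$ | $C_3$ | 5 | 7 | none |
| $E_6$ | $A_5$ | 6 | 10 | $A_2,\ B_2$ |
| $E_7$ | $D_6$ | 8 | 16 | $G_2,\ A_3$ |
| $E_8$ | $E_7$ | 12 | 28 | $D_4$ |

There is no room for two simple ideals. So $\mathfrak d$ is simple, and $\mathfrak d_1,\mathfrak d_2$ have index one.

**Step 4: $\mathfrak a=0$.** Otherwise, take a nonzero semisimple element of $\mathfrak a$. Its centralizer is a proper Levi subalgebra containing $\mathfrak s_e$. By (5), this Levi subalgebra meets $\mathfrak e(1)$ in dimension at least $2\dim\mathfrak d$. Its simple factor containing $\mathfrak s_e$ therefore has Coxeter number at least $\dim\mathfrak d+2$.

For $E_6,E_7,E_8$ this is at least $10,16,30$ respectively. But proper connected subdiagrams have Coxeter number at most $8,12,18$. Hence $\mathfrak a=0$.

**Step 5: elimination.** Now $\mathfrak g_1\cong\mathfrak g_2\cong\mathfrak d$, and $V$ is a sum of level-one $\mathfrak g_1$-modules of total dimension $\dim\mathfrak e-2\dim\mathfrak d$.

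- For $A_2\subset E_6$, we get $\dim V=62$. Level-one modules have dimension $3$, a contradiction.
- For $A_3\subset E_7$, we get $\dim V=103$. Level-one modules have dimension $4$ or $6$, a contradiction.
- For $G_2\subset E_7$, the module $V$ consists of $15$ copies of $\mathbb C^7$. Then (3) reads $30=28$.
- For $B_2\subset E_6$, let $V$ consist of $k$ copies of $\mathbb C^4$ and $l$ copies of $\mathbb C^5$. Then $4k+5l=58$, and (3) gives $k+2l=18$. There is no integer solution.

Only $D_4\subset E_8$ remains, and $\mathfrak h=\mathfrak d$ is a graph as asserted. ∎

We combine this with two classical facts.

**Hilbert's lemma.** *Let a reductive group $H$ act linearly on a vector space. Let $R$ be a graded $H$-equivariant quotient of its coordinate ring, with zero set $X$, and let $Y$ be a space of invariant linear functions. Suppose $0\in\overline{Hx}$ for every $x\in X$ annihilated by $Y$. Then $R^H$ is a finite $S(Y)$-module.*

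Indeed, a homogeneous invariant of positive degree vanishes on the zero set of $YR$. So some power of it lies in $(YR)^H=YR^H$. Thus the finitely generated algebra $R^H/YR^H$ is finite dimensional, and the graded Nakayama lemma applies. We also use the standard fact that $M^H$ is finite over $R^H$ for every finitely generated $H$-equivariant $R$-module $M$.

**Minimal vectors** (Kempf–Ness [KN]). *Let $H$ be a connected complex reductive group of automorphisms of $\mathfrak e$ with $*$-stable Lie algebra. If $e$ has minimal norm in an orbit closure $\overline{Hx}$, then $[e,e^*]\perp\operatorname{Lie}H$.*

Indeed, for $X=X^*$ in $\operatorname{Lie}H$, the derivative of $\|\exp(t\operatorname{ad}X)e\|^2$ at $t=0$ is $2(X,[e,e^*])$.

Let $\mathbf G_i$ be the connected complex subgroup of $\operatorname{Aut}\mathfrak e$ with Lie algebra $\mathfrak g_i$. Write $Z(\mathfrak g_i)$ for the center of $U(\mathfrak g_i)$.

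**Corollary 3.3.** *Under the hypotheses of Theorem A, put $A=U(\mathfrak e)/\operatorname{Ann}\Omega$. Then:*

1. *$A^{\mathbf G_2}=F\,U(\mathfrak g_1)=U(\mathfrak g_1)F$ for some finite-dimensional $\mathbf G_1$-stable subspace $F$;*
2. *$A^{\mathbf G_1\times\mathbf G_2}$ is a finite $Z(\mathfrak g_1)$-module.*

*The same statements hold with the indices interchanged.*

*Proof.* Let $x\in\overline{\mathcal O}$ satisfy $x_1=0$. We claim that $0\in\overline{\mathbf G_2x}$. If not, take a vector of minimal norm in this closure and rescale it to a unit vector $e\in\mathcal O$. Then $e_1=0$ and $h_2=0$. This contradicts Lemma 3.1 and Proposition 3.2. For complex groups, apply this argument to each factor of $\overline{\mathcal O}\times\overline{\mathcal O}$.

By Hilbert's lemma, $\operatorname{gr}(A^{\mathbf G_2})=(\operatorname{gr}A)^{\mathbf G_2}$ is finite over $S(\mathfrak g_1)$. Its $\mathbf G_1$-invariants are then finite over $S(\mathfrak g_1)^{\mathbf G_1}$. Both assertions follow by induction on the filtration degree, taking $F$ to be a large enough filtered piece of $A^{\mathbf G_2}$. The argument is symmetric in the two indices. ∎

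## 4. Proof of Theorem A

We use the following published results.

**(K)** (Kitagawa [Ki, Theorem 1.4].) Let $K_2$ be connected and let $\Omega$ be a Harish-Chandra module of finite length. The length of $H_j(\mathfrak g_2,K_2;\Omega\otimes\pi^\vee)$ as a $U(\mathfrak e)^{\mathbf G_2}$-module is bounded independently of $j$ and of the irreducible $(\mathfrak g_2,K_2)$-module $\pi$.

**(KO)** (Kobayashi–Oshima [KO]; also [Ki].) For a real reductive group, the principal series induced from irreducible finite-dimensional representations of a minimal parabolic subgroup have uniformly bounded length.

**(HC)** (Harish-Chandra; see [Wa, Chapters 3–4].) A finitely generated $(\mathfrak g_i,K_i)$-module has finite length if it is admissible, or if an ideal of finite codimension in $Z(\mathfrak g_i)$ annihilates it.

We may assume that all groups are connected. Indeed, restriction to identity components multiplies lengths by at most the number of components, and $(\mathfrak g_2,K_2)$-homology is a direct summand of $(\mathfrak g_2,K_2^\circ)$-homology. We treat lifts from $G_2$ to $G_1$. The argument uses only Corollary 3.3 and reductivity, so it applies equally in the other direction.

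**Lemma 4.1.** *For a finite-dimensional $G_1$-module $F$, the length of $F\otimes N$ is bounded as $N$ runs over the irreducible $(\mathfrak g_1,K_1)$-modules.*

*Proof.* By Casselman's subrepresentation theorem, $N$ embeds in a principal series $\operatorname{Ind}_P\sigma$, with $P$ minimal and $\sigma$ irreducible. Hence $F\otimes N\subset\operatorname{Ind}_P(F\otimes\sigma)$.

Let $F'$ be a composition factor of $F|_P$. Then $F'\otimes\sigma$ is semisimple. Each irreducible summand $\sigma'$ satisfies $\sigma\subset F'^*\otimes\sigma'$, so $\dim\sigma'\ge\dim\sigma/\dim F'$. Therefore $F\otimes\sigma$ has length at most $(\dim F)^2$ as a $P$-module. Now apply (KO). ∎

The algebra $U(\mathfrak e)^{\mathbf G_2}$ acts on $\Theta_j(\pi)$ through $B=A^{\mathbf G_2}$, and $\Theta_j(\pi)=0$ for $j>\dim\mathfrak p_2$. By (K), it suffices to bound the $\mathfrak g_1$-length of a simple $B$-subquotient $M$ of $\Theta_j(\pi)$. Such an $M$ is a $(\mathfrak g_1,K_1)$-module.

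The image of $Z(\mathfrak g_2)$ is central in $B$. It therefore acts on $M$ by scalars, by Dixmier's form of Schur's lemma. By Corollary 3.3(2) with the indices interchanged, $A^{\mathbf G_1\times\mathbf G_2}$ acts on $M$ through a finite-dimensional algebra. In particular, so does $Z(\mathfrak g_1)$.

Also $M$ is cyclic over $B=U(\mathfrak g_1)F$, and hence finitely generated over $U(\mathfrak g_1)$. By (HC), $M$ has finite length. Choose an irreducible $\mathfrak g_1$-submodule $N\subset M$. Then
$$M=BN=F\,U(\mathfrak g_1)N=FN .$$
Thus $M$ is a quotient of the $\mathfrak g_1$-module $F\otimes N$. Lemma 4.1 bounds its length independently of $M$, $j$ and $\pi$.

Finally, $\Theta^\infty(\pi)$ is a smooth Fréchet representation of moderate growth, being a quotient of one. The natural map $\Theta(\pi)\to\Theta^\infty(\pi)$ has dense image. Applying the continuous $K_1$-isotypic projections, we see that it has dense image on each isotypic component. That image is finite dimensional, so it is the whole component. The $K_1$-finite vectors of $\Theta^\infty(\pi)$ thus form a quotient of $\Theta(\pi)$. This proves Theorem A. ∎

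## 5. Proof of Theorem B(a)

The pair $D_4\times D_4$ is balanced by Section 2. The groups $G_i$ are the groups of real points of simply connected algebraic groups. So they are isomorphic exactly when their real Lie algebras $\mathfrak g_{i,0}$ are.

Choose a $K$-stable good filtration on $\Omega$, and put $R=S(\mathfrak p)/\operatorname{Ann}(\operatorname{gr}\Omega)$. The zero set of $R$ lies in $\overline{\mathcal O}\cap\mathfrak p$. Let $x$ be a point of it with $x_1=0$, and suppose that $0\notin\overline{K_{2,\mathbb C}\,x}$.

A vector of minimal norm in this closure gives a unit vector $e\in\mathcal O\cap\mathfrak p$ with $e_1=0$ and $h\perp\mathfrak k_2$. Since $h\in\mathfrak k$, we have $h_2=0$. By Lemma 3.1 and Proposition 3.2, the centralizer of $\mathfrak s_e$ in $\mathfrak g$ is the graph of an isomorphism $\mathfrak g_1\to\mathfrak g_2$. It is stable under $\theta$ and $*$, so it is defined over $\mathbb R$. This contradicts $G_1\not\cong G_2$.

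By Hilbert's lemma, $R^{K_2}$ is finite over $S(\mathfrak p_1)$. Symmetrically, $R^{K_1}$ is finite over $S(\mathfrak p_2)$.

We finish with the argument of [LS, §§5–6]. For a $K_2$-type $\tau$, the module $\operatorname{Hom}_{K_2}(\tau,\operatorname{gr}\Omega)$ is finite over $R^{K_2}$, and hence over $S(\mathfrak p_1)$. So $\operatorname{Hom}_{K_2}(\tau,\Omega)$ is finitely generated over $U(\mathfrak g_1)$. If $\tau$ occurs in $\pi$, this module surjects onto $\Theta(\pi)$, because $\tau^\vee$ generates $\pi^\vee$. Thus $\Theta(\pi)$ is finitely generated.

For a $K_1$-type $\sigma$,
$$\operatorname{Hom}_{K_1}(\sigma,\Theta(\pi))^*\cong\operatorname{Hom}_{\mathfrak g_2,K_2}\big(\operatorname{Hom}_{K_1}(\sigma,\Omega),\pi\big).$$
This is finite dimensional, since $\operatorname{Hom}_{K_1}(\sigma,\Omega)$ is finitely generated and $\pi$ is admissible. Hence $\Theta(\pi)$ is admissible, and (HC) gives finite length. The other direction is symmetric. ∎

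## 6. Proof of Theorem B(b)

We use two properties of $\Omega$. It is the Harish-Chandra module of a nontrivial irreducible unitary representation of $E$ [BK, GW]. Its annihilator is the Joseph ideal $J$, and $\operatorname{gr}J$ is the ideal of $\overline{\mathcal O}$ (Garfinkle; see [GS]).

### 6.1. A doubled space

The module $V$ is a sum of three modules $U_1\otimes U_2$. Each eight-dimensional irreducible module of each $\mathfrak g_i$ appears in exactly one of them. For each summand,
$$\mathfrak l=\mathfrak g\oplus(U_1\otimes U_2)\cong\mathfrak{so}(U_1\oplus U_2),\qquad\mathfrak e=\mathfrak l\oplus S,$$
where $S$, the sum of the other two summands, is a half-spin module.

If $U_1$ is self-conjugate, then $\mathfrak l$ is defined over $\mathbb R$ and is $\theta$-stable. The real or quaternionic structure on its standard module preserves $U_1$ and $U_2$. So $\mathfrak l_0$ is the isometry algebra of an orthogonal sum $W_1\oplus W_2$ of real quadratic spaces, or of quaternionic skew-Hermitian spaces. The algebra $\mathfrak g_{i,0}$ is the isometry algebra of $W_i$.

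Assume $\mathfrak g_{1,0}\cong\mathfrak g_{2,0}\cong\mathfrak{so}(p,q)$ with $p\ge q$. We claim that the summand can be chosen so that $W_2\cong W_1^-$, the space $W_1$ with its form negated.

- For $(4,4)$, any summand works.
- For $(5,3)$ and $(7,1)$, take $U_1$ to be the vector module. The only alternative to $W_2\cong W_1^-$ is $\mathfrak l_0=\mathfrak{so}(10,6)$ or $\mathfrak{so}(14,2)$. These have quaternionic half-spin modules, whereas $S$ is real.
- For $(8,0)$, all three summands are defined over $\mathbb R$. Since $E$ is noncompact, one of them gives a noncompact $\mathfrak l_0$, which must be $\mathfrak{so}(8,8)$.
- For $(6,2)$, take $U_1$ quaternionic, using $\mathfrak{so}(6,2)\cong\mathfrak{so}^*(8)$. Nondegenerate quaternionic skew-Hermitian spaces of equal dimension are isomorphic.

Identify $W_1\oplus W_2$ with $W\oplus W^-$, and define $h\in\mathfrak l_0$ by $h(w,w')=\frac12(w',w)$. Choose a Cartan subalgebra of $\mathfrak l$ containing $h$, with standard coordinates $\varepsilon_1,\dots,\varepsilon_8$ satisfying $\varepsilon_i(h)=\frac12$. The weights of $S$ are the $\frac12\sum\pm\varepsilon_i$ in which the number of minus signs has a fixed parity.

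We may take this parity to be even. In the quadratic case, composing the identification $W_2\cong W_1^-$ with a reflection changes the parity. In the quaternionic case, odd parity is impossible. The $\frac32$-eigenspace of $h$ in $\mathfrak e_0$ would then be a real form of an eight-dimensional irreducible module of $\mathfrak{sl}_4(\mathbb H)$, and no such real form exists.

Thus $\beta=\frac12\sum\varepsilon_i$ is a root of $\mathfrak e$ with coroot $h$, and we may choose the root vector $X_\beta$ to be real. In the grading by $h$,
$$\mathfrak e(1)=\mathfrak n\oplus\mathfrak n',\qquad\mathfrak n=\mathfrak l\cap\mathfrak e(1),\quad\mathfrak n'=S\cap\mathfrak e(1).$$
The roots in $\mathfrak n$ are the $\varepsilon_i+\varepsilon_j$, and those in $\mathfrak n'$ are the $\beta-\varepsilon_i-\varepsilon_j$. Both spaces are abelian and defined over $\mathbb R$. The bracket $\mathfrak n\times\mathfrak n'\to\mathbb CX_\beta$ is a perfect pairing.

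Let $G$ and $L$ be the groups of real points of the spin groups of $W$ and $W\oplus W^-$. They are connected, and we have maps
$$G\times G\xrightarrow{\ \iota\ }L\longrightarrow E$$
identifying the two copies of $G$ with $G_1$ and $G_2$. Let $z$ denote the nontrivial element in the kernel of the standard representation, in either $G$ or $L$. Then $\iota(z,1)=z$, and $z$ acts on $S$ by $-1$.

Let $P\subset L$ be the Siegel parabolic subgroup stabilizing the diagonal of $W\oplus W^-$. It acts on $X_\beta$ by a character $\chi:P\to\mathbb R^\times$, and its modular character is $|\chi|^{14}$. Since $\beta$ is a fundamental weight of $\mathfrak l$, the kernel $P'$ of $\chi$ is $\mathrm{SL}_8(\mathbb R)\ltimes\exp\mathfrak n_0$ or $\mathrm{SL}_4(\mathbb H)\ltimes\exp\mathfrak n_0$. In particular $P'$ is connected.

For $t>0$ put $a(t)=\exp(\frac12(\log t)h)$ and $a(-t)=z\,a(t)$. Then $\chi(a(t))=t$ and $P=P'\rtimes a(\mathbb R^\times)$.

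### 6.2. An invariant functional

The following functional is suggested by the Schrödinger model of Kazhdan and Savin [KS]. We construct it directly.

**Lemma 6.1.** *There is a nonzero continuous $P'$-invariant functional $\ell$ on $\Omega^\infty$, and a constant $c\ne0$, such that $\ell(X_\beta v)=c\,\ell(v)$ for all $v$.*

*Proof.* The abelian group $\exp(\mathfrak n_0\oplus\mathbb RX_\beta)$ acts unitarily and preserves the nuclear Fréchet space $\Omega^\infty$. By the nuclear spectral theorem [GV, Chapter I, §4], its continuous eigenfunctionals with unitary eigencharacter separate the points of $\Omega^\infty$.

Since $X_\beta$ does not annihilate $\Omega^\infty$, one such functional $\ell$ has eigenvalue $c\ne0$ on $X_\beta$. Composing $\ell$ with $\exp Y$, for $Y\in\mathfrak n'_0$, changes the eigenvalue of $X\in\mathfrak n_0$ by that of $[Y,X]\in\mathbb RX_\beta$. Because the pairing is perfect, we may arrange that $\ell(\mathfrak n\,\Omega^\infty)=0$.

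It remains to show that $\ell(X_\alpha v)=0$ for each root $\alpha=\varepsilon_i-\varepsilon_j$. By (1), the polynomial
$$r(x)=([x,X_\beta],[x,X_\alpha])-2(x,X_\beta)(x,X_\alpha)$$
vanishes on $\mathcal O$. As an element of $S^2(\mathfrak e)$ it has weight $\alpha+\beta$. Since $\alpha\perp\beta$, this weight is neither zero nor a root. So
$$r=b\,X_\beta X_\alpha+\sum b_{\gamma,\gamma'}X_\gamma X_{\gamma'},$$
where the sum runs over the other unordered pairs of roots with $\gamma+\gamma'=\alpha+\beta$. Evaluating at $x=X_{-\alpha}+X_{-\beta}$ shows that $b\ne0$.

In each of the other pairs, $\gamma(h)=\gamma'(h)=1$. Exactly one of the two roots has integral coordinates, so we may assume $X_\gamma\in\mathfrak n$.

The ideal $J$ contains an element of degree two and weight $\alpha+\beta$ with symbol $r$. This weight does not occur in $\mathbb C\oplus\mathfrak e$. So that element is the displayed expression itself, read in $U(\mathfrak e)$. Apply it to $v$ and then apply $\ell$. We get $bc\,\ell(X_\alpha v)=0$. ∎

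### 6.3. Degenerate principal series quotients

Fix an irreducible Harish-Chandra module $\pi$ of $G$. Choose $\epsilon\in\{0,1\}$ with $\pi(z)=(-1)^\epsilon$. For $s\in\mathbb C$, put $\eta_s(t)=\operatorname{sgn}(t)^\epsilon|t|^s$ and
$$I(s)=\{f\in C^\infty(L):\ f(px)=\eta_s(\chi(p))f(x)\ \text{ for }p\in P\}.$$
The Casimir operator of $\mathfrak l$ acts on $I(s)$ by $2s(s-14)$.

The group $P$ is conjugate to its opposite, by an element that inverts $\chi$ on the Levi factor. Generic irreducibility and the standard intertwining operator [Wa, Chapter 10] therefore give the following: for $s$ outside a countable set, $I(s)$ is irreducible and isomorphic to $I(14-s)$.

For $v\in\Omega^\infty$, put $\phi_v(t)=\ell(a(t)v)$. Moderate growth gives a constant $d$ and a continuous seminorm $\nu$ with
$$|\phi_v(t)|\le\nu(v)\max(|t|,|t|^{-1})^d .$$
Also
$$\phi_{X_\beta v}(t)=c\,t\,\phi_v(t).\tag{6}$$
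Iterating (6) shows that $\phi_v$ decreases rapidly as $|t|\to\infty$, with bounds that are continuous in $v$. Hence
$$\ell_s(v)=\int_{\mathbb R^\times}\phi_v(t)\,\eta_s(t)^{-1}\,d^\times t$$
defines a continuous functional, holomorphic in $s$, for $\operatorname{Re}s<-d$. It satisfies $\ell_s(pv)=\eta_s(\chi(p))\ell_s(v)$ for $p\in P$.

Choose $v$ with $\phi_v\ne0$. By (6), after replacing $v$ by $X_\beta v$ if necessary, the part of $\phi_v$ of parity $\epsilon$ is nonzero. The Mellin transform is injective, so $\ell_s(v)\ne0$ for all $s$ in the half-plane outside a discrete set. For such $s$, sending $v$ to the function $x\mapsto\ell_s(xv)$ gives a nonzero continuous $L$-map $\Omega^\infty\to I(s)$.

Composing with $I(s)\cong I(14-s)$ and renaming the parameter, we obtain the following.

**Lemma 6.2.** *For all sufficiently large real $s$ outside a countable set, $I(s)$ is irreducible and there is a nonzero continuous $L$-map $\Omega^\infty\to I(s)$.*

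By density, each of these maps is nonzero on $\Omega$. So it maps $\Omega$ onto the Harish-Chandra module $I(s)_{\rm fin}$. For distinct such $s_1,\dots,s_m>7$, the Casimir eigenvalues are distinct. Hence we have a surjection
$$\Omega\twoheadrightarrow I(s_1)_{\rm fin}\oplus\dots\oplus I(s_m)_{\rm fin}.\tag{7}$$

### 6.4. Doubling

**Lemma 6.3.** *For all sufficiently large real $s$, there is a nonzero continuous $G\times G$-invariant functional on $I(s)\widehat\otimes(\pi\boxtimes\pi^\vee)^\infty$.*

*Proof.* We use the doubling integral of [GPR],
$$Z(f,u,u^\vee)=\int_Gf(\iota(g,1))\,\langle\pi(g)u,u^\vee\rangle\,dg .$$

*Invariance.* The elements $\iota(g,g)$ lie in $P$. They lie in $P'$ because $G$ is connected and semisimple. Thus
$$f(\iota(gg_1,g_2))=f(\iota(g_2^{-1}gg_1,1)),$$
and invariance follows by a change of variable.

*Convergence.* The function $x\mapsto\|x^{-1}X_\beta\|^{-s}$ on $L$ transforms under $P$ by $|\chi|^s$. Since $P\backslash L$ is compact,
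$$|f(x)|\le\nu'(f)\,\|x^{-1}X_\beta\|^{-s}$$
for a continuous seminorm $\nu'$.

The vector $X_\beta\in S$ is fixed by the diagonal copy of $G$. It has a nonzero component in one of the two summands $U_1'\otimes U_2'$ of $S$. By Schur's lemma, that component is a nondegenerate tensor. So there is $c'>0$ with
$$\|\iota(g,1)^{-1}X_\beta\|\ge c'\,\|g^{-1}\|_{\operatorname{End}U_1'} .$$
The map $G\to\mathrm{SL}(U_1')$ has finite kernel, so the right side dominates a positive power of any norm on $G$. Matrix coefficients of $\pi$ have moderate growth. The integral therefore converges absolutely for large $s$, and is continuous in its three arguments.

*Nonvanishing.* The stabilizer in $G\times1$ of the diagonal of $W\oplus W^-$ is $\{1,z\}$, and $\dim G=28=\dim P\backslash L$. So $g\mapsto P\iota(g,1)$ is an open embedding of $G/\{1,z\}$ into $P\backslash L$.

Consequently every $\varphi\in C_c^\infty(G)$ with $\varphi(zg)=(-1)^\epsilon\varphi(g)$ has the form $\varphi(g)=f(\iota(g,1))$ for some $f\in I(s)$. Take $\langle u,u^\vee\rangle\ne0$, and take $\varphi$ supported close to $\{1,z\}$ and equal to a bump function near $1$. Since $\pi(z)=(-1)^\epsilon$, the contributions from $1$ and $z$ are equal, and $Z\ne0$. ∎

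Restricting $Z$ to the dense subspaces of finite vectors gives a nonzero map $I(s)_{\rm fin}\to\pi^\vee\boxtimes\pi$. It is surjective because the target is irreducible. Combining this with (7), we get
$$\Omega\twoheadrightarrow(\pi^\vee\boxtimes\pi)^{\oplus m}\qquad\text{for every }m .$$
So the multiplicity is infinite, and $\Theta(\pi)$ has $(\pi^\vee)^{\oplus m}$ as a quotient for every $m$.

The corresponding linearly independent invariant trilinear forms are continuous, by Lemmas 6.2 and 6.3. They give infinitely many independent invariant pairings between $\Theta^\infty(\pi)$ and $\pi^\infty$. Hence $\Theta^\infty(\pi)$ does not have finite length either. This proves Theorem B. ∎
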